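\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,linktoc=page]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Der}{\operatorname{Der}}
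\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\lev}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{Higher derivations and Nakai's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper studies when the differential operators on a complex affine variety
are generated by higher derivations or, equivalently, by the infinitesimal
cocommutative part of the universal measuring coalgebra. Nakai's conjecture
predicts that this happens only for smooth varieties. We prove that a normal
surface has this property if and only if its tangent sheaf is locally free, and
that the conjecture holds for every Cohen--Macaulay threefold with isolated
singularities. As a consequence it holds, in dimension at most three, for all
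local complete intersections and all varieties with rational singularities. The
proofs start from a criterion, valid in every dimension, for the ring of
differential operators to be a finite module over the subring generated by
derivations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A higher derivation, or Hasse--Schmidt derivation, of a commutative algebra $A$
is a sequence of linear maps $h_0=\mathrm{id},h_1,h_2,\dots$ satisfying
$h_m(ab)=\sum_{i+j=m}h_i(a)h_j(b)$. Each $h_m$ is a differential operator. The
sequence is an instance of Sweedler's notion of measuring~\cite{Sweedler}, and
so it is classified by a morphism into the universal measuring coalgebra
$P(A,A)$.

The coalgebras $P(A,B)$ are the hom-objects of an enriched category of
algebras~\cite{HLV1}. Hyland, L\'opez Franco and Vasilakopoulou
\cite[\S8]{HLV2} derived the formal theory of higher derivations from this
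enrichment and its extension to modules. One may then ask how much of the
differential calculus of $A$ is obtained in this way. Let $A$ be reduced and
finitely generated over $\C$, let $\cD(A)$ be its ring of differential
operators, and let $\Delta(A)$ be the subring generated by $A$ and the higher
derivations. The two rings agree when $A$ is smooth~\cite[\S16]{EGA}.
\emph{Nakai's conjecture}, first stated in print in~\cite{MV}, is the converse.

The conjecture has been established for curves~\cite{MV} and more generally for
varieties with smooth normalisation~\cite{Traves}, for cones over smooth
curves~\cite{BGG,Vigue}, and for various rings of
invariants~\cite{Ishibashi,LS}. More recent work constructs explicit operators
of order two on isolated hypersurface singularities. Yau, Zhu and Zuo treated
the homogeneous ones, and Li, Xiao and Zuo those of modality at most two;
see~\cite{LXZ} and the account given there. These results leave the conjecture
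open even for surfaces in $\C^3$.

Becker~\cite{Becker} and Rego~\cite{Rego} observed that $\cD(A)=\Delta(A)$
whenever the module $\Der(A)$ of derivations is projective. Thus Nakai's
conjecture implies the Zariski--Lipman conjecture, which asserts that such an
algebra is smooth. The latter is known for large classes of varieties
\cite{SvS,Kallstrom,Druel,GK}, but a recent preprint~\cite{OpenAI} presents a
singular normal surface with free tangent sheaf, which contradicts both
conjectures. We make no use of that example. It does, however, bring forward the
question of whether Nakai's conjecture can fail for any other reason.

Our aim is to show that it cannot, for Cohen--Macaulay varieties of dimension at
most three. The first main result is the converse of the observation of Becker
and Rego in codimension two. \emph{If $A$ is normal and $\cD(A)=\Delta(A)$, then
$\Der(A)$ is free at every prime of height two} (Theorem~\ref{thm:two}). Hence
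the two conjectures are equivalent for each individual normal surface. The
second is that \emph{Nakai's conjecture holds for all Cohen--Macaulay threefolds
with isolated singularities}. Together they give the conjecture for all local
complete intersections and all varieties with rational singularities of
dimension at most three (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}).
No grading is assumed. We do not settle the case of isolated singularities of
dimension four or more, nor that of threefolds which are not Cohen--Macaulay.

A basic difficulty is that long products of derivations can cancel and leave an
operator of low order. We avoid it by counting operators instead of constructing
them. The count shows, in every dimension, that $\cD(A)$ is a finite
$\Delta(A)$-module exactly when the Rees algebra of $\Der(A)$ has no divisor over
the singular locus (Theorem~\ref{thm:finite}). On a Cohen--Macaulay threefold
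this means that $\Der(A)$ is locally generated by four elements. At an isolated
singular point we exclude this by showing that the extension class of the
resulting presentation is closed, and that a closed class has smaller poles than
such an extension requires.

The paper is arranged as follows. Section~\ref{sec:background} collects what is
needed about measurings, differential operators and resolutions.
Section~\ref{sec:finite} proves the finiteness criterion, and
Section~\ref{sec:generators} translates it into bounds on the number of
generators of $\Der(A)$, which settles the case of surfaces.
Section~\ref{sec:threefolds} deals with isolated threefold singularities.
Section~\ref{sec:nakai} draws the consequences for Nakai's conjecture, including
one for hypersurfaces of arbitrary dimension.

\section{Background}\label{sec:background}

This section fixes notation and states the known results on which we rely. The
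ground field is $\C$, and $A$ always denotes a reduced, finitely generated
commutative algebra. For the language of birational geometry we
follow~\cite{KM}.

\subsection{Measurings and higher derivations}

A linear map $\phi\colon A\otimes C\to A$, with $C$ a coalgebra, is a
\emph{measuring} if its transpose $A\to\operatorname{Hom}(C,A)$ is a morphism
into the convolution algebra. Measurings correspond to coalgebra morphisms
$C\to P(A,A)$. We call $\phi$ \emph{infinitesimal} if $C$ is cocommutative and
its only simple subcoalgebra is spanned by a group-like element acting as the
identity. Higher derivations are the infinitesimal measurings by the divided
power coalgebra \cite[\S8.2]{HLV2}.

\begin{defi}
The ring of \emph{measured operators} $\Delta(A)$ is the subring of
$\operatorname{End}_\C(A)$ generated by $A$ and the maps $\phi(-\otimes c)$, for
all infinitesimal measurings $\phi$ and all $c\in C$.
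\end{defi}

The following standard lemma identifies this ring with the one in the
introduction, and with the one in the usual formulation of Nakai's conjecture.

\begin{lem}\label{lem:measured}
The ring $\Delta(A)$ is generated by $A$ and the components of higher
derivations. It is also generated by $A$ and $\Der(A)$.
\end{lem}
\begin{proof}
A derivation $\delta$ is a component of the higher derivation $(\delta^i/i!)$.
It therefore suffices to express each $\phi(-\otimes c)$ through derivations,
and for this we may assume that $C$ has finite dimension. Then $C^*$ is a
commutative local algebra with nilpotent maximal ideal $\mathfrak n$, and $\phi$
is a $C^*$-algebra endomorphism of $A\otimes C^*$ congruent to the identity
modulo $\mathfrak n$. Such an endomorphism is the exponential of its logarithm,
which lies in $\Der(A)\otimes\mathfrak n$.
\end{proof}

\subsection{Differential operators}

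We write $\cD(A)$ for Grothendieck's ring of differential operators, and we say
that $A$ has the \emph{Nakai property} if $\cD(A)=\Delta(A)$. No bound is
imposed on the length of the products needed to express an operator of given
order. The property passes to the localisations $A_s$, because
$\cD(A_s)=A_s\otimes_A\cD(A)$.

When $A$ is a domain with fraction field $\K$, the ring $\cD(A)$ consists of the
operators in $\cD(\K)$ that preserve $A$. When $A$ is a smooth domain of
dimension $n$, it is a simple $\cD(A)$-module, the order filtration has
$\gr\cD(A)=\Sym_A\Der(A)$, and $\cD(A)$ has Gelfand--Kirillov dimension $2n$.
These facts can be found in \cite[Ch.~15]{MR}.

\begin{thm}[Seidenberg \cite{Sei1,Sei2}]\label{thm:seidenberg}
A derivation of $A$ extends to the normalisation of $A$ and preserves the
radical ideal of the singular locus. If it preserves an ideal, then it preserves
the minimal primes of that ideal.
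\end{thm}

The next two lemmas are due, in substance, to Traves~\cite{Traves} and to Becker
and Rego~\cite{Becker,Rego} respectively. Their proofs are short enough to
recall.

\begin{lem}\label{lem:R1}
An algebra with the Nakai property is regular in codimension one. In particular
it is normal if it is Cohen--Macaulay.
\end{lem}
\begin{proof}
After localising around a prime of height one, we may assume that the
normalisation $\tilde A$ is smooth. The conductor $\mathfrak c$ contains a
non-zero-divisor $s$. Its powers are preserved by derivations, and hence by
$\cD(A)\supseteq s\cD(\tilde A)$. Since $\cD(\tilde A)\mathfrak c^j=\tilde A$,
we get $s\in\mathfrak c^j$ for all $j$. Krull's intersection theorem gives
$\mathfrak c=A$.
\end{proof}

\begin{lem}\label{lem:sufficient}
A normal domain $A$ has the Nakai property if all the modules
$\Sym^m_A\Der(A)$ are reflexive.
\end{lem}
\begin{proof}
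The symbol of an operator of order $m$ is a section of $\Sym^m\Der(A)$ over the
smooth locus, so by reflexivity it is an element of that module. Subtracting a
sum of products of $m$ derivations lowers the order.
\end{proof}

We shall combine our results with the following cases of the Zariski--Lipman
conjecture.

\begin{thm}[\cite{Kallstrom,Druel,GK}]\label{thm:ZL}
A normal variety with locally free tangent sheaf is smooth if it is a local
complete intersection, or is log canonical, or has rational singularities.
\end{thm}

The third case follows from the second, since the canonical divisor is Cartier
and so rational singularities are canonical \cite[Cor.~5.24]{KM}.

\subsection{Resolutions and logarithmic forms}\label{sec:resolutions}

The material of this subsection is used only in Section~\ref{sec:threefolds}.
Let $F$ be a prime divisor on a normal variety, with local equation $t$ at its
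generic point. For a rational $p$-form $\varphi$, we write $\ord_F\varphi$ for
the largest $j$ such that $\varphi\in t^j\Omega^p(\log F)$ at that point. This
number depends only on the valuation defined by $F$. In a finite extension of
function fields it is multiplied by the ramification index.

\begin{thm}\label{thm:birational}
Let $\mu\colon Y\to Y'$ be a projective birational morphism, with $Y$ smooth and
$Y'$ normal, and let $N$ be a $\Q$-divisor on $Y$.
\begin{enumerate}
\item\label{it:KV} If $N$ is $\mu$-nef with simple normal crossing support, then
$R^i\mu_*\cO_Y(K_Y+\lceil N\rceil)=0$ for $i>0$.
\item\label{it:neg} If $-N$ is $\mu$-nef and $\mu_*N\geq0$, then $N\geq0$, and
each fibre of $\mu$ that meets the support of $N$ is contained in it.
\item\label{it:GKKP} Let $(Y',E')$ be a log canonical pair with $E'$ reduced and
$Y'\setminus E'$ smooth. If a form $\varphi$ is regular on $Y'\setminus E'$ and
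$\ord_F\varphi\geq0$ for the components $F$ of $E'$, then $\ord_F\varphi\geq0$
for every prime divisor $F$ over $Y'$.
\end{enumerate}
\end{thm}

These are the Kawamata--Viehweg vanishing theorem \cite[Cor.~2.68]{KM}, the
negativity lemma \cite[Lemma~3.39]{KM}, and the extension theorem
\cite[Thm.~1.5]{GKKP}.

Now let $X$ be a normal affine threefold with a point $x$ such that
$U=X\setminus\{x\}$ is smooth. We shrink $X$ around $x$ whenever convenient. By
a \emph{resolution} we mean a projective birational morphism $\pi\colon Y\to X$
from a smooth variety, which is an isomorphism over $U$ and whose reduced fibre
$E$ over $x$ is a simple normal crossing divisor. A $\Q$-divisor $N$ is
\emph{anti-nef} if $-N$ is nef over $X$.

For a $\Q$-divisor $B$ supported on $E$, put
\[
\Omega^p\lev{B}=\Omega^p_Y(\log E)(\fl{B}),\qquad
\cQ^p\lev{B}=\Omega^p_Y(*E)/\Omega^p\lev{B},
\]
where $\Omega^p_Y(*E)$ allows arbitrary poles along $E$. The exterior product
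sends $\Omega^p\lev{B}\otimes\Omega^q\lev{B'}$ into $\Omega^{p+q}\lev{B+B'}$. As
the inclusion of $U$ in $Y$ is affine, we have
\begin{equation}\label{eq:local}
H^i(Y,\Omega^p_Y(*E))=H^i(U,\Omega^p_U),\qquad
H^i(Y,\cQ^p\lev{B})=H^{i+1}_E(Y,\Omega^p\lev{B}).
\end{equation}

\begin{thm}\label{thm:isolated}
Let $Y\to X$ be a resolution as above.
\begin{enumerate}
\item\label{it:antinef} If $N$ is an anti-nef $\Q$-divisor supported on $E$, then
$H^i_E(Y,\cO_Y(\fl{N}))=0$ for $i\leq2$. In particular $H^1(Y,\cO_Y)$ embeds in
$H^1(U,\cO_U)$.
\item\label{it:steenbrink} $H^1_E(Y,\Omega^1_Y(\log E))=0$.
\item\label{it:SvS} Every $1$-form on $U$ extends regularly to $Y$. If the
tangent sheaf of $X$ is free, then $X$ is smooth.
\end{enumerate}
\end{thm}

For a vector bundle $\mathcal E$ and $i\leq2$, the space $H^i_E(Y,\mathcal E)$
is dual to $H^{3-i}(Y,\mathcal E^\vee(K_Y))$; see \cite[App.~A]{GKK}. Under this
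duality the first statement is Kawamata--Viehweg vanishing, and the second is
Steenbrink's vanishing of $H^2(Y,\Omega_Y^2(\log E)(-E))$
\cite[Thm.~2]{Steenbrink}. The third is due to van Straten and
Steenbrink~\cite{SvS}.

\section{Finiteness over the measured operators}\label{sec:finite}

In this section $A$ is a normal domain of dimension $n$, with fraction field
$\K$. We write $T=\Der(A)$, and $\fs$ for the radical ideal of the singular
locus. We determine when $\cD(A)$ is a finite module over $\Delta(A)$. The
obstruction is a valuation on $\cD(\K)$, which we construct first.

\subsection{The Rees algebra of derivations}

\begin{defi}
The \emph{Rees algebra} $\cR$ of $T$ is the graded $A$-subalgebra of
$\Sym_\K\Der(\K)$ generated by $T$. Its normalisation is denoted by
$\tilde\cR$.
\end{defi}

Both are finitely generated domains of dimension $2n$. Over the smooth locus of
$\Spec A$, their spectra agree with the cotangent bundle. What matters for us is
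whether the remaining part, defined by $\fs$, contains a divisor.

\begin{ex}
Let $A=\C[x^2,xy,y^2]$. Then $T$ is generated by $x\partial_x$, $x\partial_y$,
$y\partial_x$ and $y\partial_y$, and $\cR/\fs\cR$ is the coordinate ring of the
$2\times2$ matrices of rank at most one. It has dimension $3=2n-1$, so there is
a divisor over the singular point. The ring $\cD(A)$ is not finite over
$\Delta(A)$: it contains the operators $\partial_x^{2j}$ of arbitrarily negative
degree, whereas $\Delta(A)$ lives in non-negative degrees.
\end{ex}

\subsection{A valuation on differential operators}

Suppose that $\fP$ is a prime of height one in $\tilde\cR$ that contains $\fs$.
Then $V=\tilde\cR_\fP\cap\K$ is a discrete valuation ring of $\K$ containing
$A$. Let $t$ be a uniformiser, so that $\fs\subseteq tV$. The $V$-submodule
$VT$ of $\Der(\K)$ is free of rank $n$; let $\partial_1,\dots,\partial_n$ be a
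basis. The ordered monomials in the $\partial_i$ form a basis of $\cD(\K)$ as a
left $\K$-vector space. Let $\cW$ be their span over $V$, and for a non-zero
$P\in\cD(\K)$ let $w(P)$ be the largest $j$ such that $P\in t^j\cW$.

\begin{lem}\label{lem:valuation}
The module $\cW$ is a ring containing $\Delta(A)$, and $w(PP')=w(P)+w(P')$ for
all non-zero $P,P'\in\cD(\K)$.
\end{lem}
\begin{proof}
Each $\delta\in T$ acts as a derivation of $\cR$, by $\delta$ in degree zero and
by $[\delta,-]$ in degree one. By Theorem~\ref{thm:seidenberg} this derivation
extends to $\tilde\cR$ and preserves $\fs\tilde\cR$, together with its minimal
prime $\fP$. Hence $\delta$ preserves $V$ and $tV$, and $VT$ is closed under the
bracket. Any product of elements of $V$ and of the $\partial_i$ can therefore be
reordered with coefficients in $V$. So $\cW$ is a ring, and it contains
$\Delta(A)$ by Lemma~\ref{lem:measured}.

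Since $t^{-1}\partial_it=\partial_i+\partial_i(t)/t$, conjugation by $t$ is an
automorphism of $\cW$, and $t\cW$ is a two-sided ideal. The graded ring of
$\cW/t\cW$ for the order filtration is a polynomial ring over the field $V/tV$.
Thus $\cW/t\cW$ has no zero divisors, which gives the formula for $w$.
\end{proof}

\begin{lem}\label{lem:monomials}
There are $u_1,\dots,u_{2n-1}\in A\cup T$ such that the operators
$u^\alpha=u_1^{\alpha_1}\cdots u_{2n-1}^{\alpha_{2n-1}}$ have linearly
independent images over $\C$ in $\cW/t\cW$.
\end{lem}
\begin{proof}
The residue field $\kappa(\fP)$ has transcendence degree $2n-1$ and is algebraic
over the image of $\cR$. So we can choose $u_1,\dots,u_{2n-1}\in A\cup T$ with
algebraically independent images in $\kappa(\fP)$.

Suppose that a non-trivial combination $\sum c_\alpha u^\alpha$ lies in $t\cW$.
Let $m$ be the largest number of factors from $T$ in a monomial that occurs. The
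symbol of degree $m$ is the sum of the terms with $m$ such factors, now computed
in the commutative ring $\cR$. It lies in
$t\Sym^m_V(VT)\subseteq\fP\tilde\cR_\fP$, and this contradicts algebraic
independence.
\end{proof}

\subsection{A finiteness theorem}

\begin{thm}\label{thm:finite}
The following are equivalent for a normal domain $A$ of dimension $n$.
\begin{enumerate}
\item\label{it:f1} $\cD(A)$ is finitely generated as a right
$\Delta(A)$-module.
\item\label{it:f2} There is a non-zero $s\in A$ such that
$s\cD(A)\subseteq\Delta(A)$.
\item\label{it:f3} Either $A$ is smooth or $\dim\cR/\fs\cR\leq2n-2$.
\end{enumerate}
\end{thm}
\begin{proof}
Every operator is a left $\K$-linear combination of products of elements of $T$.
If $\cD(A)=\sum P_i\Delta(A)$ is a finite sum, we can thus find $s\neq0$ with
all $sP_i\in\Delta(A)$. So (\ref{it:f1}) implies (\ref{it:f2}).

Assume (\ref{it:f3}). The preimage of the singular locus in $\Spec\tilde\cR$ has
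codimension at least two. By normality, $\tilde\cR$ is the ring of all functions
on the cotangent bundle of the smooth locus. Consequently
\[
\cR\subseteq\gr\Delta(A)\subseteq\gr\cD(A)\subseteq\tilde\cR .
\]
Then $\gr\cD(A)$ is a finite $\cR$-module, and lifting homogeneous generators
gives (\ref{it:f1}).

Finally, assume that (\ref{it:f2}) holds and (\ref{it:f3}) fails. There is then
a prime $\fP$ as in the previous subsection. For a non-zero $P\in\cD(A)$ and
every $j\geq1$, Lemma~\ref{lem:valuation} gives $w(s)+jw(P)=w(sP^j)\geq0$. Hence
$w(P)\geq0$, that is, $\cD(A)\subseteq\cW$.

Since $A$ is normal, the proper ideal $\fs$ contains a regular sequence $x,y$.
If $P\in\cD(A)$ and $yP\in x\cD(A)$, then all values of $P$ are divisible by
$x$, and so $P\in x\cD(A)$. We claim that the operators $x^ay^bu^\alpha$, with
the $u_i$ of Lemma~\ref{lem:monomials}, are linearly independent over $\C$.
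Suppose that
\[
\sum_{a,b}x^ay^bP_{ab}=0,
\]
where the $P_{ab}$ are linear combinations of the $u^\alpha$, not all trivial.
After cancelling a power of $x$, there is a least $b$ for which $P_{0b}$ is
non-trivial. Then $y^b(P_{0b}+yP')\in x\cD(A)$ for some $P'\in\cD(A)$, whence
\[
P_{0b}\in x\cD(A)+y\cD(A)\subseteq t\cW .
\]
This contradicts Lemma~\ref{lem:monomials} and proves the claim.

We have found $2n+1$ operators whose ordered monomials are linearly independent.
They generate an algebra of Gelfand--Kirillov dimension at least $2n+1$. But
this algebra lies in the ring of differential operators on a smooth affine open
subset of $\Spec A$, which has Gelfand--Kirillov dimension $2n$.
\end{proof}

\section{Generators for the module of derivations}\label{sec:generators}

We keep the notation of the previous section, and read
Theorem~\ref{thm:finite} at primes of small height. This leads to a description
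of the Nakai property for normal surfaces, and for normal Cohen--Macaulay
threefolds, in terms of $T$ alone.

\begin{lem}\label{lem:reduction}
Suppose that $A$ satisfies the conditions of Theorem~\ref{thm:finite}, and let
$\fp$ be a prime of height $h\geq2$. There is a submodule $M\subseteq T_\fp$,
generated by $n+h-2$ elements, such that $\cR_\fp$ is finite over $A_\fp[M]$.
\end{lem}
\begin{proof}
If $A_\fp$ is regular, take $M=T_\fp$. Otherwise $\fs\subseteq\fp$, and the
fibre $\cR\otimes_A\kappa(\fp)$ has dimension at most $(2n-2)-(n-h)$. It is
generated in degree one over an infinite field, so it is finite over a
subalgebra generated by $n+h-2$ elements of degree one. Let $M$ be generated by
lifts of these. By Nakayama's lemma, $M\cR_\fp$ contains all elements of large
degree, and the finiteness follows.
\end{proof}

\subsection{Codimension two}

\begin{thm}\label{thm:two}
Let $A$ be a normal domain such that $\cD(A)$ is a finite right
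$\Delta(A)$-module, for instance one with the Nakai property. Then $\Der(A)$ is
free at every prime of height at most two. In particular, a normal affine
surface has the Nakai property if and only if its tangent sheaf is locally free.
\end{thm}
\begin{proof}
Only primes of height two need attention. The module $M$ of
Lemma~\ref{lem:reduction} has $n$ generators, and it has rank $n$ because
$\cR_\fp$ is finite over $A_\fp[M]$. So $M$ is free, and $A_\fp[M]$ is a
polynomial ring over $A_\fp$. This ring is normal and has the same fraction
field as $\cR_\fp$. Hence the two are equal, and $T_\fp=M$. The converse for
surfaces is Lemma~\ref{lem:sufficient}.
\end{proof}

\subsection{Codimension three}

\begin{prop}\label{prop:three}
Let $A$ be a normal domain with the Nakai property, and let $\fp$ be a prime of
height three such that $R=A_\fp$ is Cohen--Macaulay. There is an exact sequence
\[
0\longrightarrow K_R\longrightarrow R^{n+1}\longrightarrow T_\fp
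\longrightarrow0,
\]
where $K_R$ is the canonical module.
\end{prop}
\begin{proof}
Take $R^{n+1}\to T_\fp$ with image the module $M$ of
Lemma~\ref{lem:reduction}. On the punctured spectrum $U$ of $R$, the module $T$
is locally free by Theorem~\ref{thm:two}. A polynomial ring is not finite over
the subalgebra generated by a proper subspace of its linear forms, so $M$ spans
every fibre of $T$ over $U$. The kernel of $\cO_U^{n+1}\to T|_U$ is thus a line
bundle isomorphic to $(\det T|_U)^{-1}=K_R|_U$. Since $K_R$ has depth three, we
have $H^0(U,K_R)=K_R$ and $H^1(U,K_R)=0$. As $T_\fp$ is reflexive, taking
sections over $U$ gives the sequence.
\end{proof}

\begin{cor}
A normal Cohen--Macaulay domain of dimension three has the Nakai property if and
only if $T$ is free at the primes of height two and is generated by four
elements at each maximal ideal.
\end{cor}
\begin{proof}
We have just proved necessity. Conversely, let $R$ be the localisation at a
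maximal ideal. The kernel of a surjection $R^4\to T\otimes R$ is reflexive of
rank one, and determinants identify it with $K_R$. So $\Sym^m(T\otimes R)$ is
the cokernel of an injection $K_R\otimes\Sym^{m-1}R^4\to\Sym^mR^4$, and it has
depth at least two. Being locally free on the punctured spectrum, it is
reflexive. Now apply Lemma~\ref{lem:sufficient}.
\end{proof}

\section{Isolated threefold singularities}\label{sec:threefolds}

This section shows that the derivations of an isolated Cohen--Macaulay threefold
singularity cannot be generated by four elements. Throughout, $\bar X$ is a
Cohen--Macaulay affine threefold with a point $\bar x$ such that
$\bar U=\bar X\setminus\{\bar x\}$ is smooth. We assume that its tangent sheaf is
generated by vector fields $\delta_1,\dots,\delta_4$. The Cohen--Macaulay
hypothesis enters through
\begin{equation}\label{eq:CM}
H^1(\bar U,\cO_{\bar U})=0=H^1(\bar U,\Omega^3_{\bar U}).
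\end{equation}

Two ideas are borrowed. The connection and the closed class constructed below
imitate the adjoint connection and the Bianchi identity of a transitive Lie
algebroid~\cite{Mackenzie}, although our bracket need not satisfy the Jacobi
identity. The use of the exterior derivative to remove poles goes back
to~\cite{SvS}.

\subsection{A connection on the canonical bundle}

Let $\rho$ be the map from $\cO^4$ to the tangent sheaf that sends the basis
vector $e_a$ to $\delta_a$. Choose global sections $\gamma_{ab}=-\gamma_{ba}$ of
$\cO^4$ with $\rho(\gamma_{ab})=[\delta_a,\delta_b]$. For local sections
$u=\sum u_ae_a$ and $v=\sum v_ae_a$, define
\begin{equation}\label{eq:bracket}
[u,v]=\sum_{a,b}u_av_b\gamma_{ab}
+\sum_a\bigl(\rho(u)(v_a)-\rho(v)(u_a)\bigr)e_a .
\end{equation}
This bracket is alternating, and it satisfies $\rho[u,v]=[\rho u,\rho v]$ and
$[u,fv]=f[u,v]+\rho(u)(f)v$.

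On $\bar U$, the kernel $\cF$ of $\rho$ is a line bundle isomorphic to
$\Omega^3_{\bar U}$. For a section $v$ of $\cF$, the bracket $[u,v]$ lies in
$\cF$ and is $\cO$-linear in $u$. It vanishes when $u$ also lies in $\cF$, since
$\cF$ has rank one. Therefore $\nabla_{\rho(u)}v=[u,v]$ defines a connection on
$\cF$.

\begin{lem}\label{lem:torsion}
After shrinking $\bar X$, a positive power of $\Omega^3_{\bar U}$ is trivial.
\end{lem}
\begin{proof}
Take a resolution $\pi\colon Y\to\bar X$ and extend $\cF$ to a line bundle
$\cF_Y$. The connection forms of $\nabla$ in local trivialisations of $\cF_Y$
differ by regular forms. They define a global section of $\cQ^1\lev{0}$, which
vanishes by \eqref{eq:local} and
Theorem~\ref{thm:isolated}(\ref{it:steenbrink}). So $\nabla$ has logarithmic
poles. Its residue along each component $F$ of $E$ is a constant $a_F$, because
$F$ is projective. By the residue formula \cite[App.~B]{EV},
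\[
\cF_Y\cdot C=-\sum_Fa_F\,(F\cdot C)\qquad\text{for every curve }C\subseteq E .
\]
These linear equations for the $a_F$ have integer coefficients, so they also
have a rational solution. Hence some positive power of $\cF$ extends to a line
bundle $\mathcal N$ on $Y$ that is numerically trivial on $E$.

After passing to a further power, $\mathcal N|_E$ is algebraically equivalent to
zero \cite[Thm.~9.6.3]{Kleiman}, so its class in $H^2(E,\mathbb Z)$ vanishes. We
have $R^1\pi_*\cO_Y=0$ by \eqref{eq:CM} and
Theorem~\ref{thm:isolated}(\ref{it:antinef}). The exponential sequence now shows
that $\mathcal N$ is analytically trivial near $E$. Thus $\pi_*\mathcal N$ is
free at $\bar x$ analytically, and therefore algebraically.
\end{proof}

Let $X\to\bar X$ be the index one cover \cite[Def.~5.19]{KM}, with cyclic group
$\Gamma$. The variety $X$ is normal and has a single point $x$ over $\bar x$,
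and $U=X\setminus\{x\}$ is \'etale over $\bar U$. There is a nowhere vanishing
$3$-form $\omega$ on $U$ that transforms under a character $\psi$ of $\Gamma$.
The cover need not be Cohen--Macaulay, but \eqref{eq:CM} says that
\begin{equation}\label{eq:characters}
\text{the characters $1$ and $\psi^{-1}$ do not occur in }H^1(U,\cO_U).
\end{equation}
The vector fields $\delta_a$ and the bracket \eqref{eq:bracket} lift to $X$, and
we keep their names.

\subsection{The extension class}

Put $g_a=(-1)^a\omega(\delta_1,\dots,\widehat{\delta_a},\dots,\delta_4)$ and
$g=\sum g_ae_a$. The $g_a$ are regular functions on $X$ without common zeros on
$U$, and there is an exact sequence
\begin{equation}\label{eq:extension}
0\longrightarrow\cO_U\xrightarrow{\ g\ }\cO_U^4\xrightarrow{\ \rho\ }T_U
\longrightarrow0 .
\end{equation}
We identify $1$-forms with the linear forms on $\cO_U^4$ that vanish on $g$, and
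likewise for $2$-forms. The connection is given by a $\Gamma$-invariant $1$-form
$\beta$ on $U$, determined by
\begin{equation}\label{eq:beta}
[u,g]=\beta(u)g .
\end{equation}
On the members of an affine cover of $U$, choose linear forms $r_i$ on $\cO^4$
with $r_i(g)=1$. The cocycle $r_i-r_j$ represents the class
$\varepsilon\in H^1(U,\Omega^1_U)$ of \eqref{eq:extension}.

\begin{lem}\label{lem:closed}
We have $d\varepsilon+\beta\wedge\varepsilon=0$ in $H^1(U,\Omega^2_U)$.
\end{lem}
\begin{proof}
The expression
\[
\Theta_i(u,v)=\rho(u)\bigl(r_i(v)\bigr)-\rho(v)\bigl(r_i(u)\bigr)-r_i([u,v])
+\beta(u)r_i(v)-\beta(v)r_i(u)
\]
is alternating and $\cO$-bilinear. By \eqref{eq:beta} it vanishes for $v=g$, so
it is a $2$-form. The usual formula for the exterior derivative gives
$\Theta_i-\Theta_j=d(r_i-r_j)+\beta\wedge(r_i-r_j)$.
\end{proof}

We want to prove that some $g_a$ is a unit at $x$. \emph{For the rest of the
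section we assume the contrary}, so that the ideal $I=(g_1,\dots,g_4)$ has zero
set $\{x\}$. For a prime divisor $F$ lying over $x$, put
\[
d_F=\min_a\ord_Fg_a\geq1,\qquad z_F=-\ord_F\omega .
\]

Taking $u=e_a$ in \eqref{eq:beta} shows that $\delta_a(I)\subseteq I$. So the
$\delta_a$ lift to the normalised blow-up of $I$, where they are tangent to the
exceptional divisor by Theorem~\ref{thm:seidenberg}. Let $Y_1$ be the functorial
log resolution of that blow-up with its reduced exceptional divisor. Then
$Y_1\to X$ is a $\Gamma$-equivariant resolution, with fibre $E_1$ over $x$, and
the $\delta_a$ lift to vector fields that are logarithmic along $E_1$
\cite[Cor.~4.7]{GKK}.

\begin{lem}\label{lem:oneforms}
The $1$-forms $\beta$ and $\omega(\delta_a,\delta_b,-)$ are sections of
$\Omega^1_{Y_1}(\log E_1)(-E_1)$.
\end{lem}
\begin{proof}
Let $\alpha$ be one of these forms. It transforms under a character
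$\chi\in\{1,\psi\}$, and it is regular on $Y_1$ by
Theorem~\ref{thm:isolated}(\ref{it:SvS}). We use the mixed Hodge structure on
$H=H^1(E_1,\C)$, for which see~\cite{PS}. Its Hodge filtration satisfies
\[
\mathrm{Fil}^1H=H^0\bigl(\Omega^1_{Y_1}/\Omega^1_{Y_1}(\log E_1)(-E_1)\bigr),
\qquad H/\mathrm{Fil}^1H=H^1(E_1,\cO_{E_1}).
\]
The weights are at most one, so $\mathrm{Fil}^1H$ meets its complex conjugate
trivially. If the image of $\alpha$ in $\mathrm{Fil}^1H$ were non-zero, its
conjugate would show that $\chi^{-1}$ occurs in $H^1(E_1,\cO_{E_1})$.

The map $H^1(Y_1,\cO)\to H^1(E_1,\cO)$ is onto, because $E_1$ is a deformation
retract of small analytic neighbourhoods and so the surjection from $H$ factors
through it. Moreover $H^1(Y_1,\cO)$ embeds in $H^1(U,\cO)$. Thus $\chi^{-1}$
would occur in $H^1(U,\cO)$, contrary to \eqref{eq:characters}.
\end{proof}

Write $\varphi_a$ for the $2$-form $\omega(\delta_a,-,-)$.

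\begin{lem}\label{lem:c}
There is a rational number $c\geq0$ such that $z_F+cd_F>0$ for some component
$F$ of $E_1$, and
\[
\ord_F\varphi_a>(c-1)d_F
\]
for every component $F$ of $E_1$ and every $a$.
\end{lem}
\begin{proof}
If all $z_F\leq0$, choose $c$ so that the largest of the numbers $z_F+cd_F$ lies
strictly between $0$ and $1$. Since $\delta_a$ is logarithmic, we have
$\ord_F\varphi_a\geq-z_F>cd_F-1\geq(c-1)d_F$.

If some $z_F>0$, take $c=0$. Given $F$, renumber so that $\ord_Fg_4=d_F$. For
$\{a,b,b'\}=\{1,2,3\}$, linear algebra gives
\[
\omega(\delta_a,\delta_b,-)\wedge\omega(\delta_a,\delta_{b'},-)
=\pm g_4\varphi_a .
\]
By Lemma~\ref{lem:oneforms} we get $\ord_F\varphi_a\geq2-d_F$ for $a\leq3$. The
same bound holds for $\varphi_4=-\sum_{a\leq3}(g_a/g_4)\varphi_a$.
\end{proof}

\subsection{A minimal model}

We next construct the divisor against which the poles of $\varepsilon$ will be
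measured. On $Y_1$ put $D_1=\sum d_FF$ and $Z_1=\sum z_FF$, the sums running
over the components of $E_1$. Taking $\dv\omega$ as canonical divisor, we have
$K_{Y_1}+E_1=-Z_1$. The sheaf $\cO(-D_1)=I\cO_{Y_1}$ is globally generated. Let
$G$ be $c/m$ times a general member of $|-mD_1|$, for an integer $m>c$. Then
$(Y_1,E_1+G)$ is a simple normal crossing pair with
\[
K_{Y_1}+E_1+G\sim_\Q-(Z_1+cD_1).
\]

Run the log minimal model program for this threefold pair over $X$
\cite{FA,KM}. It changes nothing over $U$, and it ends with a $\Q$-factorial
divisorial log terminal pair whose log canonical divisor is nef over $X$. Call
its underlying variety $Y_0$, and let $E_0$, $D_0$, $Z_0$ be the transforms of
$E_1$, $D_1$, $Z_1$. Then $(Y_0,E_0)$ is log canonical, and
\[
L_0=Z_0+cD_0
\]
is anti-nef.

Fix a resolution $Y\to X$ with morphisms $\nu\colon Y\to Y_1$ and
$\mu\colon Y\to Y_0$ over $X$. On $Y$ define $D$ and $Z$ as before, so that
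$D=\nu^*D_1$ is anti-nef, and put $L=\mu^*L_0$. We have
\begin{equation}\label{eq:discrepancies}
\mu^*Z_0\geq Z,\qquad L\geq\nu^*(Z_1+cD_1).
\end{equation}
The first inequality says that $(Y_0,E_0)$ is log canonical. The second says
that the program does not decrease discrepancies \cite[Lemma~3.38]{KM}.

By \eqref{eq:discrepancies} and Lemma~\ref{lem:c}, the anti-nef divisor $L$ is
non-zero. By the negativity lemma, its coefficient is positive on every
component of $E$. In particular $E_0$ is non-empty and $E=\mu^{-1}(E_0)$. From
now on the notation of Section~\ref{sec:resolutions} refers to $Y$.

\begin{lem}\label{lem:vanishing}
Let $M$ be a $\Q$-divisor supported on $E_0$. Suppose that $M-Z_0=\mu_*N$ for an
anti-nef $\Q$-divisor $N$ supported on $E$. Then
$H^0(Y,\cQ^3\lev{\mu^*M})=0$.
\end{lem}
\begin{proof}
Put $\mathcal L=\Omega^3\lev{\mu^*M}$. For small rational $\eta>0$ we have
$\mathcal L=\cO_Y(K_Y+\lceil\mu^*M+\eta L\rceil)$, so $R^i\mu_*\mathcal L=0$ for
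$i>0$ by Theorem~\ref{thm:birational}(\ref{it:KV}). Division by $\omega$
identifies $\mathcal L$ with $\cO_Y(\fl{\mu^*M-Z})$.

For a rational function $f$, the following conditions are equivalent over any
open subset of $Y_0$:
\[
\dv f+\mu^*M-Z\geq0,\qquad \dv f+M-Z_0\geq0,\qquad \dv f+N\geq0 .
\]
Indeed, the outer conditions imply the middle one by pushing forward. The middle
one implies the first by \eqref{eq:discrepancies}, and the last by the
negativity lemma. Hence $\mu_*\mathcal L\cong\mu_*\cO_Y(\fl{N})$. The Leray
spectral sequences give
\[
H^1_E(Y,\mathcal L)\cong H^1_{E_0}\bigl(Y_0,\mu_*\cO_Y(\fl{N})\bigr)
\subseteq H^1_E\bigl(Y,\cO_Y(\fl{N})\bigr).
\]
The last group vanishes by Theorem~\ref{thm:isolated}(\ref{it:antinef}), and we
conclude by \eqref{eq:local}.
\end{proof}

\begin{lem}\label{lem:twisted}
Let $M=\sum m_FF$ be a $\Q$-divisor supported on $E_0$. If a $p$-form $\varphi$
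on $U$ has $\ord_F\varphi\geq-m_F$ for every component $F$ of $E_0$, then it is
a section of $\Omega^p\lev{\mu^*M}$.
\end{lem}
\begin{proof}
The statement is local on $Y_0$, so we may assume that $mM=\dv f$ for a positive
integer $m$ and a rational function $f$. Let $Y'$ be the normalisation of $Y_0$
in the field generated by a root $f^{1/m}$, and let $E'$ be the reduced preimage
of $E_0$. The cover is \'etale outside $E_0$. So $K_{Y'}+E'$ is the pullback of
$K_{Y_0}+E_0$, and $(Y',E')$ is log canonical \cite[Prop.~5.20]{KM}.

The form $f^{1/m}\varphi$ has non-negative order along $E'$. By
Theorem~\ref{thm:birational}(\ref{it:GKKP}), it has non-negative order along
every divisor over $Y'$. Applying this to a divisor above a component $F$ of
$E$, we obtain $\ord_F\varphi+\frac1m\ord_Ff\geq0$, as required.
\end{proof}

\subsection{The poles of the extension class}

\begin{prop}\label{prop:poles}
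The class $\varepsilon$ lies in the image of $H^1(Y,\Omega^1\lev{L})$.
\end{prop}
\begin{proof}
Let $\tau\geq1$ be rational, and abbreviate $\cQ^p\lev{\tau L}$ to $\cQ^p$. We
first show that
\begin{equation}\label{eq:injective}
d\colon H^1(Y,\cQ^1)\longrightarrow H^1(Y,\cQ^2)\quad\text{is injective.}
\end{equation}

The complex of sheaves $0\to\cQ^0\to\cQ^1\to\cQ^2\to\cQ^3\to0$ is exact. To see
this, filter it by raising the pole order along one component $F$ at a time. The
quotients are $\Omega^\bullet\lev{B+F}/\Omega^\bullet\lev{B}$, with $B$ integral
and effective. If $t$ is a local coordinate defining $F$, the Lie derivative
along $t\partial_t$ is homotopic to zero on such a quotient by Cartan's formula.
But it acts as minus the coefficient of $F$ in $B+F$, which is non-zero.

Let $\mathcal K$ be the kernel of $\cQ^2\to\cQ^3$. We have $H^1(Y,\cQ^0)=0$ by
\eqref{eq:local} and Theorem~\ref{thm:isolated}(\ref{it:antinef}), so
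$H^1(Y,\cQ^1)$ embeds in $H^1(Y,\mathcal K)$. We also have $H^0(Y,\cQ^3)=0$, by
Lemma~\ref{lem:vanishing} with $M=\tau L_0$ and $N=(\tau-1)L+cD$. So
$H^1(Y,\mathcal K)$ embeds in $H^1(Y,\cQ^2)$, and \eqref{eq:injective} follows.

Say that a class in $H^1(U,\Omega^p_U)$ has \emph{level at most $\tau$} if it
comes from $H^1(Y,\Omega^p\lev{\tau L})$ or, equivalently, vanishes in
$H^1(Y,\cQ^p\lev{\tau L})$. Every class has finite level, since $L$ has support
$E$. By \eqref{eq:injective}, if $d\varepsilon$ has level at most $\tau$ and
$\tau\geq1$, then so does $\varepsilon$.

Choose a rational $\eta>0$ with $\eta L\leq E$. Pulling back along $\nu$,
Lemma~\ref{lem:oneforms} shows that $\beta$ is a section of
$\Omega^1\lev{-\eta L}$. Suppose that $\varepsilon$ has level at most $\tau$. By
Lemma~\ref{lem:closed}, the class $d\varepsilon=-\beta\wedge\varepsilon$ has
level at most $\tau-\eta$. Hence $\varepsilon$ has level at most
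$\max(1,\tau-\eta)$. After finitely many steps we reach level one.
\end{proof}

We can now derive the contradiction, and with it the result of this section.

\begin{thm}\label{thm:four}
Let $\bar X$ be a Cohen--Macaulay threefold that is smooth outside a point
$\bar x$. If its tangent sheaf is generated by four elements at $\bar x$, then
$\bar X$ is smooth.
\end{thm}
\begin{proof}
We keep the notation and the assumption made above. The components of $E_0$ are
transforms of components of $E_1$. By Lemmas~\ref{lem:c} and~\ref{lem:twisted},
there is thus a rational number $0<\eta<1$ such that every $\varphi_a$ is a
section of $\Omega^2\lev{(1-c-\eta)\mu^*D_0}$. Put
\[
M=L_0+(1-c-\eta)D_0=Z_0+(1-\eta)D_0 .
\]

Cover $Y$ by affine open sets $V_i$, and choose the linear forms $r_i$ on the
affine sets $V_i\setminus E$. By Proposition~\ref{prop:poles}, after adding a
$1$-form to each $r_i$, the differences $r_i-r_j$ are sections of
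$\Omega^1\lev{L}$. For each $a$, it follows that
\[
\bigl(r_i(e_a)-r_j(e_a)\bigr)\,\omega=(r_i-r_j)\wedge\varphi_a
\]
is a section of $\Omega^3\lev{\mu^*M}$. So the forms $r_i(e_a)\omega$ define a
global section of $\cQ^3\lev{\mu^*M}$. It is zero, by
Lemma~\ref{lem:vanishing} with $N=(1-\eta)D$.

Let $F$ be the strict transform on $Y$ of a component of $E_0$, and let $V_i$
meet $F$. We have shown that
$\ord_F(r_i(e_a)\omega)\geq-z_F-(1-\eta)d_F$, that is,
\[
\ord_Fr_i(e_a)\geq-(1-\eta)d_F\qquad\text{for all }a .
\]
Then $1=r_i(g)=\sum_ag_ar_i(e_a)$ has order at least $\eta d_F>0$ along $F$,
which is absurd.

Hence some $g_a$ is a unit at $x$, and after shrinking $\bar X$ three of the
vector fields form a basis of $T_U$. Since $U\to\bar U$ is \'etale and
surjective, they form a basis of $T_{\bar U}$, and by reflexivity of the tangent
sheaf of $\bar X$. So $\bar X$ is smooth by
Theorem~\ref{thm:isolated}(\ref{it:SvS}).
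\end{proof}

\section{Nakai's conjecture}\label{sec:nakai}

It remains to combine the preceding sections. A normal algebra is a finite
product of normal domains, and the Nakai property passes to the factors, so the
results on domains apply to it.

\subsection{Dimension at most three}

\begin{thm}\label{thm:main}
Let $A$ be a reduced, finitely generated Cohen--Macaulay $\C$-algebra of
dimension at most three whose differential operators are generated by higher
derivations. Then $A$ is normal, every irreducible component of its singular
locus has codimension two, and $\Der(A)$ is free at the generic point of each
such component.
\end{thm}
\begin{proof}
Normality is Lemma~\ref{lem:R1}, and freeness in codimension two is
Theorem~\ref{thm:two}. A component of codimension three would be an isolated
singular point of a threefold. By Proposition~\ref{prop:three} the derivations
would be generated there by four elements, contrary to Theorem~\ref{thm:four}.
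\end{proof}

\begin{cor}\label{cor:main}
Nakai's conjecture holds for the following complex affine varieties.
\begin{enumerate}
\item Cohen--Macaulay threefolds with isolated singularities.
\item Reduced local complete intersections of dimension at most three.
\item Varieties of dimension at most three that have rational singularities, or
that are Cohen--Macaulay and log canonical.
\end{enumerate}
In arbitrary dimension, a variety with the Nakai property is smooth in
codimension two if it is a local complete intersection, or is log canonical, or
has rational singularities.
\end{cor}
\begin{proof}
For the last statement, the variety is normal, by Lemma~\ref{lem:R1} in the
first case and by definition in the others. The open set on which its tangent
sheaf is locally free contains all points of codimension two by
Theorem~\ref{thm:two}, and it is smooth by Theorem~\ref{thm:ZL}. Thus a variety
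in the list that has the Nakai property is Cohen--Macaulay and smooth in
codimension two. By Theorem~\ref{thm:main} it is smooth.
\end{proof}

\subsection{Hypersurfaces}

For hypersurfaces, the structure theorems for perfect ideals can replace
Section~\ref{sec:threefolds}, and they work at non-closed points. In height two
the argument below recovers the hypersurface case of the Zariski--Lipman
conjecture, due to Scheja and Storch~\cite{SS}.

\begin{prop}
A reduced hypersurface $A=\C[x_0,\dots,x_n]/(f)$ with the Nakai property is
smooth in codimension three.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:R1}, the algebra $A$ is normal. Suppose that the singular
locus has a generic point $\fp$ of height $h\in\{2,3\}$. Put $R=A_\fp=S/(f)$,
where $S$ is the corresponding localisation of the polynomial ring. Let
$J\subseteq R$ be generated by the partial derivatives of $f$. Then $R/J$ is
non-zero of finite length, and $\Der(A)_\fp$ is the kernel of $R^{n+1}\to J$.

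By Theorem~\ref{thm:two} and Proposition~\ref{prop:three}, the module $R/J$ has
a free resolution of length $h$. When $h=3$, its last term $K_R\cong R$ has rank
one. If $h=2$, the Hilbert--Burch theorem presents $J$ as the ideal of maximal
minors of an $(m+1)\times m$ matrix. If $h=3$, the Buchsbaum--Eisenbud theorem
presents it as the ideal of submaximal Pfaffians of an alternating matrix of odd
size~\cite{BE}.

Lift the matrix to one of the same kind over $S$, and let $\mathfrak a$ be its
ideal of minors or Pfaffians. This proper ideal has height at most $h$, while
$\dim S=h+1$ and $\mathfrak aR=J$. Hence there is a prime
$\mathfrak q\supseteq\mathfrak a$ with $\dim S/\mathfrak q=1$ and
$f\notin\mathfrak q$. Let $V$ be a localisation of the normalisation of
$S/\mathfrak q$ at a maximal ideal. In this discrete valuation ring, $f$ is a
non-zero non-unit that divides all its partial derivatives. By the chain rule,
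$f$ divides $\partial(f)$ for every $\C$-derivation $\partial$ of $V$. But $V$
is essentially of finite type over $\C$, so it has a derivation sending a
uniformiser to $1$, and this derivation lowers the valuation of $f$.
\end{proof}

\begin{rmk}
At a normal isolated singularity of dimension $n$, the Nakai property provides
$2n-2$ vector fields that span the tangent space at every nearby smooth point,
by Lemma~\ref{lem:reduction}. We do not know whether such vector fields can
exist when $n\geq4$. Their relations then form a bundle of rank $n-2>1$, and the
construction of the connection in Section~\ref{sec:threefolds} no longer
applies.
\end{rmk}

\end{document}
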